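# The coarse Baum–Connes conjecture fails for groups of type F and for aspherical manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite aspherical 2-complex whose fundamental group violates the coarse Novikov conjecture. The same group admits no $\mathcal Z$-structure, which answers a question of Bestvina. In every dimension at least four we construct a closed aspherical manifold whose universal cover violates the coarse Baum–Connes conjecture.

## 1. Introduction

For a metric space $X$ of bounded geometry, the coarse Baum–Connes conjecture [Ro93, HR95] asserts that the assembly map
$$\mu_X\colon KX_*(X)\longrightarrow K_*(C^*X)$$
is an isomorphism. The coarse Novikov conjecture asserts that it is injective. The motivating case is the universal cover of a finite aspherical complex, above all of a closed aspherical manifold. The fundamental group of such a complex is said to be of *type F*. In this case the coarse Baum–Connes conjecture implies the Novikov conjecture by descent [Ro96].

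### Previous results

Yu proved the conjecture for spaces that coarsely embed in Hilbert space [Yu00]. Counterexamples without bounded geometry appear in [Yu98, DFW03]. With bounded geometry the following is known.

- Surjectivity fails for certain expanders (Higson; Higson–Lafforgue–Skandalis [HLS02]; Willett–Yu [WY12]) and for certain warped cones [KSV25]. Finn-Sell and Wright [FW14] explained the expander examples through their boundary conjecture.
- Injectivity fails for certain coarse disjoint unions of finite graphs (OpenAI [OA1], and [OA2] for the maximal version).
- There is a finitely generated torsion-free group whose equivariant Baum–Connes map is not injective [OA3]. That group is not claimed to be finitely presented.
- Sapir [Sa14] constructed closed aspherical manifolds whose universal covers coarsely contain expanders. This does not decide the coarse conjecture for those covers, since the conjecture does not pass to subspaces.

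To my knowledge, the coarse conjecture has remained open for groups of type F and for aspherical manifolds.

### New results

**Theorem A.** There is a finite aspherical 2-complex $Y$ such that, for $G=\pi_1Y$ with a word metric, the kernel of $\mu_G$ contains an element of infinite order in $KX_0(G)$.

**Theorem B.** This group $G$ admits no $\mathcal Z$-structure.

**Theorem C.** For every $m\ge4$ there is a closed aspherical PL $m$-manifold $M$ such that the cokernel of
$$\mu_{\widetilde M}\colon KX_1(\widetilde M)\to K_1(C^*\widetilde M)$$
contains an element of infinite order.

Bestvina [Be96] introduced $\mathcal Z$-structures to axiomatize the boundaries of hyperbolic and CAT(0) groups. He asked whether every group of type F has one, and Farrell and Lafont [FL05] asked the equivariant version; see also [GM20, §8]. Theorem B answers both questions negatively. Its proof uses no operator algebras.

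Section 8 adds two complements to [FW14]. The boundary assembly map of $G$ is not injective, and there is an expander that satisfies the coarse Baum–Connes conjecture.

These results do not disprove the classical Novikov conjecture. They also leave open the injectivity of $\mu_{\widetilde M}$ for closed aspherical $M$.

### Method and credit

We attach to $\mathbb Z^2$ a half-space in which each lattice point is replaced by an expander. The Roe algebra sees a true half-space, so the class of the plane has index zero. The attached graph has no short cycles, so it fits into a 2-dimensional group, where a plane cannot bound.

Averaging over expander fibres (Lemma 5) is the transfer principle of [OA1]. A voltage cover of a layered graph is used as a relator in [OA3], there with Heisenberg voltages. The labelling and diagram arguments follow Gromov, Osajda and Gruber [Gr03, Os20, Gru15]. We also use Sapir's embedding theorem and Davis's reflection trick.

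The new ingredients are a computable relator with $\mathbb Z^2$ symmetry that gives an aspherical presentation (§§3–4), a winding-number obstruction to boundaries (§6), and the conversion of a kernel class for $G$ into a cokernel class for a Davis manifold (§7).

## 2. Conventions

A connected graph is identified with its vertex set and path metric. Groups carry left-invariant word metrics. For a bounded-degree graph $X$, the Roe algebra $C^*X$ is the norm closure of the finite-propagation operators on $\ell^2(X)\otimes\ell^2(\mathbb N)$ with compact matrix entries. The notation $C^*G$ always means the Roe algebra. We write $K^{lf}_*$ for locally finite K-homology.

We use the following standard facts [HR95, HR00].

**(F1)** A coarse map $f$ induces a map $f_*$ on the K-theory of Roe algebras. It is given by conjugation with any isometry that *covers* $f$, meaning that it is supported within bounded distance of the graph of $f$. Close maps induce the same homomorphism.

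**(F2)** For a proper metric space $E$ there is an index map $\operatorname{ind}\colon K^{lf}_*(E)\to K_*(C^*E)$, natural for continuous coarse maps. If $E$ is the universal cover of a finite aspherical complex, then $K^{lf}_*(E)=KX_*(E)$ and $\operatorname{ind}=\mu_E$.

**(F3)** The index map of $\mathbb R^3$ is an isomorphism, and $K_*(C^*(\mathbb N\times\mathbb Z^2))=0$.

## 3. A labelled tower of expanders

Let $X_n$ be the Cayley graph of $SL_2(\mathbb Z/3^n)$ with generators $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$. For $n\ge1$ it is connected and 4-regular, with $24\cdot27^{n-1}$ vertices.

The two matrices freely generate a finite-index subgroup of $SL_2(\mathbb Z)$. By Selberg's theorem [Lu94, Ch. 4] there is $\varepsilon>0$ such that
$$\varepsilon\sum_{x\in X_n}|f(x)-\bar f|^2\le\sum_{\text{edges }xy}|f(x)-f(y)|^2\tag{1}$$
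for all $n$ and $f$, where $\bar f$ is the mean of $f$.

For $n\ge2$, a nontrivial reduced word of length at most $n$ gives a nonidentity integer matrix of norm at most $(1+\sqrt2)^n<3^n-1$. So $X_n$ has girth greater than $n$.

Put $V=\bigsqcup_{n\ge32}X_n$, and say that the vertices of $X_n$ have *level* $n$. Let $h_1,h_2$ be the standard basis of $\mathbb Z^2$. For each $n\ge32$ and each $v\in\{0,h_1,h_2\}$ we add $|X_n|/12$ edges from $X_n$ to $X_{n+1}$, called *rungs of voltage $v$*. The result is a connected graph $\Theta$.

**Lemma 1.** The rungs can be chosen computably and pairwise disjoint, so that every embedded cycle of $\Theta$ is longer than the level of each of its vertices.

*Proof.* Add the rungs one at a time, in order of $n$. Degrees stay at most 5. When a rung from $X_n$ to $X_{n+1}$ is to be added, more than half the vertices of each of these levels are unused. Take the first unused $x\in X_n$. Join it to the first unused $y\in X_{n+1}$ at distance greater than $n$ from $x$ in the current graph. Such a $y$ exists because $5^{n+1}<|X_{n+1}|/2$.

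A cycle without rungs lies in one $X_n$, and the girth bound applies. Otherwise, suppose the last of its rungs to be added joins $X_n$ to $X_{n+1}$. Then the cycle has length at least $n+2$, and its levels are at most $n+1$. ∎

A path is *reduced* if it has no backtracking.

**Lemma 2.** There is a computable colouring $\chi$ of $V$ with finitely many colours such that:

(a) distinct vertices at distance at most 2 have different colours;

(b) if two different reduced paths have the same colour sequence, and one starts at level $n$, then they have fewer than $n/8$ edges.

*Proof.* A greedy colouring gives (a). We take its product with three further colourings, one for each residue $i$ modulo 3.

For $k\ge3$ let $B_k$ be the subgraph induced on the levels in $[2^k,2^{k+3})$, and put $m_k=2^{k-3}$. Then $|B_k|\le27^{64m_k}$, and $B_k$ has girth greater than $2^k$. The blocks $B_k$ with $k\equiv i$ partition $V$. Put $C=50\cdot27^{64}$ and $q=(12C)^3$. We colour these blocks successively with $q$ colours so that the following holds.

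> $(*)$ Let $j\le k$ with $j\equiv k\equiv i$. Let $P\subset B_k$ and $Q\subset B_j$ be reduced paths with $m_j$ vertices, such that $P(t)\ne Q(t)$ for every position $t$. Then $P$ and $Q$ have different colour sequences.

Suppose the blocks before $B_k$ are coloured. Colour the vertices of $B_k$ independently and uniformly. Each pair $(P,Q)$ in $(*)$ defines a bad event of *size* $m=m_j$, consisting of $m$ equalities of colours. The paths are embedded, so each vertex occurs in at most two of these equalities. Hence at least $m/3$ of them involve pairwise disjoint vertices, and the event has probability at most $q^{-m/3}=(12C)^{-m}$.

A given vertex is involved in at most $2m\,5^m(5\cdot27^{64})^m\le C^m$ events of size $m$. Give each event of size $m$ the weight $w=(3C)^{-m}$. The weights at a vertex sum to at most $1/2$, so the product of the factors $1-w$ at that vertex is at least $1/2$. An event of size $m$ involves at most $2m$ vertices, and
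$$(12C)^{-m}=(3C)^{-m}\,2^{-2m}.$$
By the Lovász local lemma [AS, Lemma 5.1.1], some colouring of $B_k$ avoids all bad events. Exhaustive search finds one.

To prove (b), let $Q\ne P$ have the same colour sequence and start at levels $n\le n'$ respectively. By (a), if they agreed at one position they would agree at all positions. So they agree at none.

Suppose they have at least $n/8$ edges, and truncate both to $\lfloor n/8\rfloor$ vertices. Their levels then lie in $[7n/8,9n/8]$ and $[7n'/8,9n'/8]$. Each interval contains at most one power of 2. Choose a residue $i$ different from the exponents of these powers. Then $Q\subset B_j$ and $P\subset B_k$, with $j\le k$ and $j\equiv k\equiv i$. Since $m_j\le\lfloor n/8\rfloor$, this contradicts $(*)$. ∎

Order the colours, and let $S$ be the finite set of increasing pairs of colours. Orient each edge of $\Theta$ towards its larger colour. Label an edge $e$ from $x$ to $y$ by $\ell(e)=(\chi(x),\chi(y))\in S$, and label the reverse edge by $\ell(e)^{-1}$. By (a), a path is determined by its initial vertex and its label.

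A *piece* is a nontrivial reduced path whose label is also the label of a different path. Nontrivial subpaths of pieces are pieces. We claim:

> **(C6)** No nontrivial reduced closed path in $\Theta$ is a concatenation of fewer than six pieces.

Such a path contains an embedded cycle as a subpath, say of length $L$. By Lemma 1 the levels on this cycle are less than $L$. By Lemma 2(b), every piece in it is shorter than $L/8$. This proves the claim.

For an oriented edge $e$, define $v(e)\in\mathbb Z^2$ to be $0$ if $e$ lies in a level, the voltage if $e$ is an upward rung, and minus the voltage if $e$ is a downward rung. Let $\Omega$ be the graph on $V\times\mathbb Z^2$ that joins $(x,h)$ to $(y,h+v(e))$ for each edge $e$ from $x$ to $y$.

Call the subgraphs $X_n\times\{h\}$ *fibres*. Collapsing them gives a graph $\Lambda$ with vertices $(n,h)$, $n\ge32$, in which $(n,h)$ is joined to $(n+1,h+v)$ for $v\in\{0,h_1,h_2\}$. Both graphs are connected. In these coordinates $\Lambda$ is bi-Lipschitz equivalent to $\mathbb N\times\mathbb Z^2$.

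## 4. The group

Build a 2-complex $K$ from the following cells:

- a torus with vertex $o$, loops $h_1,h_2$, and one square;
- a second vertex $o'$ with one loop for each element of $S$;
- an edge $t_x$ from $o$ to $o'$ for each $x\in V$;
- for each positively oriented edge $e$ of $\Theta$ from $x$ to $y$, a 2-cell $D_e$ with boundary $t_x\,\ell(e)\,t_y^{-1}\,v(e)^{-1}$.

Here $v(e)$ is read as a letter $h_i^{\pm1}$ or as the empty word.

Fix $x_0\in X_{32}$. Put $\Gamma=\pi_1(K,o)$ and $g_x=[t_xt_{x_0}^{-1}]$, and use $t_{x_0}$ to regard the letters of $S$ as elements of $\Gamma$. Then $g_x\ell(e)=v(e)g_y$. Therefore
$$\Phi\colon\Omega\to\Gamma,\qquad\Phi(x,h)=hg_x,$$
sends adjacent vertices to elements that differ by right multiplication by a letter of $S^{\pm1}$.

**Proposition 3.** The complex $K$ is aspherical, and $\Phi$ is injective. In particular $\mathbb Z^2$ embeds in $\Gamma$.

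*Proof.* A diagram over $K$ is *reduced* if no two cells are mirror images across a common edge. Let $\Delta$ be either a reduced spherical diagram, or a reduced van Kampen diagram with boundary $w\,t_xt_y^{-1}$, where $w$ is a word in $h_1,h_2$. In the second case place $\Delta$ in the sphere. We show that $\Delta$ has no $S$-edges.

Suppose otherwise, and let $\Sigma$ be a component of the union of the $S$-edges. At a vertex over $o'$, each corner of a cell of $\Delta$ lies between an $S$-edge and a $t$-edge. The only other possible corner over $o'$ is the single outer corner, between $t_x$ and $t_y$. So each corner of the plane graph $\Sigma$ contains exactly one $t$-edge, with at most one *exceptional* corner. Label an ordinary corner by $z\in V$ if it contains $t_z$.

Each side of an edge of $\Sigma$ lies on a cell $D_e$, and we say that this side lifts to $e$. The label of an adjacent ordinary corner is the corresponding endpoint of $e$. Hence the boundary walk of a face of $\Sigma$ lifts to a closed path in $\Theta$, unless it passes through the exceptional corner.

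Each edge of $K$ occurs at most once in the boundary of $D_e$. Since $\Delta$ is reduced, it follows that:

- the two sides of an edge of $\Sigma$ have different lifts;
- lifted walks do not backtrack at ordinary corners.

The label of a reduced path is a reduced word. So a vertex of valence one in $\Sigma$ must carry the exceptional corner.

Declare as *nodes* all vertices of $\Sigma$ of valence at least three, together with one chosen vertex. Choose it to carry the exceptional corner if $\Sigma$ has one. The nodes cut $\Sigma$ into arcs. The two sides of an arc lift to different paths with the same label, so these lifts are pieces. By (C6), all faces but at most one have at least six arcs in their boundary walk.

Let $N_0,N_1,N_2$ be the numbers of nodes, arcs and faces. Then $2N_1\ge3N_0-2$ and $2N_1\ge6N_2-5$. Euler's formula gives
$$12=6N_0-6N_1+6N_2\le(4N_1+4)-6N_1+(2N_1+5)=9,$$
a contradiction. Thus $\Delta$ has no $S$-edges, and so no cells $D_e$.

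A reduced spherical diagram would therefore lie over the torus. It would tile the sphere by squares with all valences at least four, which is impossible. A 2-complex with no reduced spherical diagrams is aspherical [Ge87].

If $hg_x=g_y$, the loop $h\,t_xt_y^{-1}$ bounds a reduced van Kampen diagram. By the above, it is null-homotopic in the union of the torus and the 1-skeleton of $K$. The fundamental group of that union is the free product of $\mathbb Z^2$ with the free group on $S$ and the $g_z$, $z\ne x_0$. Hence $x=y$ and $h=0$. ∎

Choose a computable spanning tree of $\Theta$, made of a spanning tree in each level and one rung of voltage $0$ between consecutive levels. Let $w_x$ be the label of the tree path from $x_0$ to $x$.

The complex $K$ is the double mapping cylinder of the maps from $\Theta$ to the torus and to the rose on $S$. Replacing $\Theta$ by a wedge of circles shows that $K$ is homotopy equivalent to the complex of the presentation
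$$\Gamma=\bigl\langle h_1,h_2,S\ \bigm|\ [h_1,h_2],\ \ w_x\ell(e)w_y^{-1}v(e)^{-1}\ \ (e\text{ from }x\text{ to }y\text{ not in the tree})\bigr\rangle.$$
This presentation is aspherical and has finitely many generators. It is also recursive: the relator of $e$ is computable, and its cyclic reduction is longer than the levels of $x$ and $y$.

**Sapir's theorem** [Sa14, Theorem 1.1]. *Every finitely generated group with a recursive aspherical presentation embeds in a group with a finite aspherical presentation.*

We obtain a finite aspherical 2-complex $Y$ with
$$\mathbb Z^2\le\Gamma\le G=\pi_1Y.$$
The map $\Phi\colon\Omega\to G$ is injective and Lipschitz, hence coarse.

Let $j_0\colon\mathbb R^2\to\widetilde Y$ be the $\mathbb Z^2$-equivariant lift of a cellular map from the torus to $Y$ inducing the inclusion. Put $y_0=j_0(0)$, and fix a point $p$ of the unit sphere $S^2\subset\mathbb R^3$.

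**Lemma 4.** There is an open 2-cell of $\widetilde Y$ with the following property. If $\kappa\colon\widetilde Y\to S^2$ collapses its complement to $p$, then the compactly supported map $\kappa j_0$ has degree $d\ne0$.

*Proof.* The map from the torus to $\widetilde Y/\mathbb Z^2$ is a homotopy equivalence. So the fundamental cycle of the torus maps to a nonzero cellular 2-cycle. Take a cell with coefficient $d\ne0$ in this cycle, and lift it to $\widetilde Y$. ∎

## 5. Proof of Theorem A

The next lemma is a form of the transfer principle in [OA1]. We include the proof.

**Lemma 5.** Let $c\colon B\to A$ be a surjective 1-Lipschitz map of connected bounded-degree graphs, with finite fibres $B_a$. Suppose that for some $\varepsilon>0$:

(i) every induced subgraph $B_a$ satisfies inequality (1);

(ii) for every edge $aa'$, the number $N_{aa'}$ of edges from $B_a$ to $B_{a'}$ is at least $\varepsilon\sqrt{|B_a||B_{a'}|}$.

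Let $J$ be the isometry sending $\delta_a$ to the normalized indicator function of $B_a$, tensored with the identity of $\ell^2(\mathbb N)$. Then $\operatorname{Ad}J$ maps $C^*A$ into $C^*B$, and $c_*(\operatorname{Ad}J)_*=\mathrm{id}$ on K-theory.

*Proof.* By (i), the projection $P=JJ^*$ is a continuous function of the fibrewise Laplacian. So it is a norm limit of finite-propagation operators.

Let $T$ be a bounded operator over $A$ of propagation at most one. Define $\widehat T$ over $B$ by $\widehat T_{bb}=T_{aa}$ for $b\in B_a$, and by
$$\widehat T_{bb'}=\frac{\sqrt{|B_a||B_{a'}|}}{N_{aa'}}\,T_{aa'}$$
for each edge $bb'$ above an edge $aa'$. All other entries are zero. By (ii) and bounded degree, $\widehat T$ is bounded. It has propagation at most one, and it has compact entries if $T$ does. By construction $J^*\widehat TJ=T$, so $JTJ^*=P\widehat TP$.

Since $A$ has bounded degree, every finite-propagation operator with compact entries is a finite sum of products of a diagonal operator with compact entries and partial translations along edges. It follows that $J(C^*A)J^*\subset C^*B$.

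Finally, if an isometry $I$ covers $c$, then $IJ$ covers the identity of $A$. ∎

The lemma applies to $\Omega\to\Lambda$, since there $N_{aa'}=|X_n|/12$ and $|X_{n+1}|=27|X_n|$.

Let $\iota\colon\mathbb Z^2\to\Omega$ be the coarse map $h\mapsto(x_0,h)$. The fibres of level 32 have a fixed diameter, so the restriction of $J$ to $\ell^2(\{32\}\times\mathbb Z^2)$ covers $\iota$. Therefore $\iota_*$ factors through $K_*(C^*\Lambda)$, which is zero by (F3). Since $\Phi\iota$ is the inclusion of $\mathbb Z^2$ in $G$, we conclude that
$$K_*(C^*\mathbb Z^2)\to K_*(C^*G)\quad\text{is the zero map.}$$

Put $\xi=(j_0)_*[\mathbb R^2]\in K_0^{lf}(\widetilde Y)=KX_0(G)$. By naturality, $\mu_G(\xi)=0$. The restriction of $\xi$ to the open cell of Lemma 4 is $d$ times a generator of $K_0^{lf}(\mathbb R^2)=\mathbb Z$. So $\xi$ has infinite order. This proves Theorem A. ∎

## 6. Proof of Theorem B

A function $u$ on a graph is *slowly oscillating* if $|u(x)-u(y)|\to0$ as the edge $xy$ tends to infinity.

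**Lemma 6.** Let $u\colon G\to\mathbb C$ be slowly oscillating, with $|u|=1$ outside a finite set. For large integers $R$, the linear interpolation of $u$ has winding number zero around the boundary of the square $[-R,R]^2$ in $\mathbb Z^2$.

*Proof.* The function $f=u\Phi$ on $\Omega$ has the same two properties. For $a\in\Lambda$ let $\bar f(a)$ be its mean on the fibre over $a$. By (1), the mean of $|f-\bar f(a)|^2$ on that fibre tends to zero as $a\to\infty$. In particular $|\bar f(a)|\to1$.

For an edge $aa'$ of $\Lambda$, the edges $bb'$ above it form a matching that covers at least $1/324$ of each of the two fibres. Average the inequality
$$|\bar f(a)-\bar f(a')|\le|\bar f(a)-f(b)|+|f(b)-f(b')|+|f(b')-\bar f(a')|$$
over this matching. It follows that $\bar f$ is slowly oscillating on $\Lambda$.

The multilinear extension of $\bar f$ to $[32,\infty)\times\mathbb R^2$ is therefore nonzero outside a bounded set. The boundary of a large square at level 32 bounds the other five faces of a large box, so $\bar f$ has winding number zero around it. Finally, $\bar f(32,h)-u(h)\to0$ as $h\to\infty$. ∎

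A *$\mathcal Z$-structure* on $G$ consists of a compact metric absolute retract $\overline X$, a $\mathcal Z$-set $Z\subset\overline X$, and a proper cocompact action of $G$ on $X=\overline X\setminus Z$. It must satisfy the *nullity condition*: for each compact $C\subset X$, the diameter of $gC$ in $\overline X$ tends to zero as $g\to\infty$. Being a $\mathcal Z$-set means that $Z$ is closed and $\overline X$ can be homotoped instantly off $Z$. In particular $X$ is contractible. Bestvina also requires finite dimension, which we do not need.

Suppose such a structure exists. The action is free, because $G$ is torsion-free. So there are $G$-maps $\alpha\colon\widetilde Y\to X$ and $\beta\colon X\to\widetilde Y$. They are proper by cocompactness. The composite $\beta\alpha$ is $G$-homotopic, hence properly homotopic, to the identity.

Let $\gamma\in\check H^2_c(X)=\check H^2(\overline X,Z)$ be the pullback of the generator of $H^2(S^2,p)$ under $\kappa\beta$. By Lemma 4, it evaluates to $d$ on the proper plane $\alpha j_0$.

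Since $\check H^2(\overline X)=0$, the class $\gamma$ is the coboundary of a class in $\check H^1(Z)$. Represent that class by a map $Z\to S^1$. Extend it to a continuous $u\colon\overline X\to\mathbb C$ with $|u|=1$ near $Z$. By naturality of the coboundary, $u\alpha j_0$ has winding number $\pm d$ around large squares.

By nullity and uniform continuity, $g\mapsto u(g\,\alpha(y_0))$ is slowly oscillating. It has modulus one outside a finite set. For the same reason, its linear interpolation along the edges of $\mathbb Z^2$ differs from $u\alpha j_0$ by a function tending to zero. Lemma 6 now gives $d=0$, a contradiction. ∎

## 7. Proof of Theorem C

### The manifold

Fix $m\ge4$. Thicken $Y$ to a homotopy equivalent compact PL $m$-manifold $N$, and choose a flag PL triangulation of $\partial N$. Let $L$ be the preimage of $\partial N$ in $\widetilde N$. It is a locally finite flag complex of dimension $m-1$, on which $G$ acts freely and cocompactly.

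Let $W$ be the right-angled Coxeter group of $L$. Its generators are the vertices of $L$. They are involutions, and adjacent ones commute. Put $\Pi=W\rtimes G$.

Davis's reflection trick [Da08, §11.1] gives a closed aspherical PL $m$-manifold $M$ whose fundamental group $\pi$ is a finite-index subgroup of $\Pi$ containing $G$.

Put $U=\widetilde M$, with a lifted triangulation and path metric. Let $j\colon\mathbb R^2\to U$ be the equivariant lift of a PL map from the torus inducing $\mathbb Z^2\le\pi$. Identify $\pi$ with the orbit of $j(0)$.

Since $U$ is a contractible manifold, Poincaré duality shows that restriction from $K^{lf}_*(U)$ to any open coordinate ball is an isomorphism. The image of $j$ misses such a ball. Hence
$$j_*[\mathbb R^2]=0\quad\text{in }K_0^{lf}(U).\tag{2}$$
So the index of the plane now vanishes for two different reasons. We shall show that their difference is a class outside the image of assembly.

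### A slowly oscillating map to the sphere

**Lemma 7.** There is a continuous map $k\colon U\to S^2$ such that:

(a) $\operatorname{diam}k(\tau)\to0$ as the simplex $\tau$ tends to infinity;

(b) on each bounded neighbourhood of $G$, we have $k=p$ outside a compact set;

(c) $kj$ has degree $d$.

*Proof.* Generate $\Pi$ by a finite generating set of $G$ and by representatives $s_1,\dots,s_l$ of the $G$-orbits of vertices of $L$. Write $x\in\Pi$ as $w(x)g$, with $w(x)\in W$ and $g\in G$. Right multiplication by a generator of $G$ fixes $w(x)$. Right multiplication by $s_i$ multiplies $w(x)$ on the right by the vertex $gs_ig^{-1}$.

By Tits's solution of the word problem, any two reduced words for $w\in W$ differ by commutations. So the letters of a reduced word form a poset that depends only on $w$. Its order is generated by putting a letter below each later letter that is not adjacent to it in $L$. The minimal letters span a simplex $\sigma(w)$ of $L$. Right multiplication by a vertex adds or deletes one maximal letter.

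For a vertex $s$ of $L$ define
$$H_s=\{x\in\Pi:s\in\sigma(w(x))\},\qquad a_s(x)=\operatorname{dist}(x,\Pi\setminus H_s),\qquad a=\sum_sa_s.$$
Each $a_s$ is 1-Lipschitz, and at most $m$ of them are nonzero at any point. Also $a(x)>0$ exactly when $x\notin G$.

*Claim: $a$ tends to infinity on each $H_s$.*

Consider the number of letters of $w(x)$ lying at or above a minimal letter $s$, taken to be zero if there is no such minimal letter. This is a 1-Lipschitz function of $x$ that vanishes outside $H_s$, so it is at most $a_s(x)$. Summing over $s$ shows that the Coxeter length satisfies $|w(x)|\le a(x)$.

Suppose $x\in H_s$ and $a(x)\le R$. Then $x$ lies within distance $R$ of some $y=wg\in H_s$ with a neighbour $ys_i\notin H_s$, and $|w|\le2R$. In passing to $ys_i$, the deleted maximal letter must be the minimal letter $s$. Therefore $gs_ig^{-1}=s$, which leaves finitely many choices of $g$. Moreover every other letter of $w$ is adjacent to $s$ in $L$, which leaves finitely many choices of $w$. This proves the claim.

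Choose a continuous $G$-map $\lambda\colon L\to\widetilde Y$. It is proper and uniformly continuous. Define $\rho\colon\Pi\to\widetilde Y$ by
$$\rho(g)=gy_0\quad(g\in G),\qquad\rho(x)=\lambda\Bigl(\sum_s\frac{a_s(x)}{a(x)}\,s\Bigr)\quad(x\notin G).$$
For neighbours outside $G$, the two simplices $\sigma$ are nested. For $g\in G$, the simplex belonging to $gs_i$ is the translate of the vertex $s_i$ by $g$. Hence $\rho$ is Lipschitz.

Let $C\subset\widetilde Y$ be bounded. Then $\rho^{-1}(C)$ lies in the union of a finite subset of $G$ and finitely many $H_s$. Along an edge at $x$ with both ends outside $G$, the barycentric coordinates change by at most $2m/a(x)$ in $\ell^1$. The claim therefore gives
$$\operatorname{dist}(\rho x,\rho x')\to0\quad\text{as the edge }xx'\to\infty\text{ with }\rho(x)\in C.\tag{3}$$

Transfer $\rho$ to the vertices of $U$ by a nearest-point map to $\pi$. The space $\widetilde Y$ is a contractible cocompact complex. So there is a function $\eta$, with $\eta(t)\to0$ as $t\to0$, such that every subset of diameter at most $t$ contracts inside a set of diameter at most $\eta(t)$. Using these contractions, extend $\rho$ over the skeleta of $U$. We obtain a continuous map $\hat\rho\colon U\to\widetilde Y$. Images of simplices have uniformly bounded diameter, and this diameter is small whenever the images of the vertices are close together.

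Put $k=\kappa\hat\rho$. Since $\kappa$ is constant outside a compact set, (3) gives (a). On $G$ the map $\hat\rho$ is close to $g\mapsto gy_0$, which gives (b). Finally, $\hat\rho j$ is close to $j_0$, hence properly homotopic to it, which gives (c). ∎

### A coarse map to $\mathbb R^3$

Let $A$ be the graph obtained from a Cayley graph of $\pi$ and a disjoint copy of $\Lambda$ by joining each $h\in\mathbb Z^2$ to $(32,h)$. Form $B$ in the same way from $\pi$ and $\Omega$, joining $h$ to $(x_0,h)$. There are two coarse maps
$$c\colon B\to A,\qquad\varphi\colon B\to\pi\subset U.$$
Both are the identity on $\pi$. On $\Omega$, the map $c$ collapses the fibres and $\varphi=\Phi$. Lemma 5 applies to $c$, after decreasing $\varepsilon$. Let $J$ be the resulting isometry.

Put
$$E=(U\times\{0\})\cup\bigl(j(\mathbb R^2)\times[0,\infty)\bigr)\subset U\times\mathbb R.$$
The map $A\to E$ given by $g\mapsto(g,0)$ and $(n,h)\mapsto(h,n-32)$ is a coarse equivalence. We use it to regard $A$ as lying in $E$.

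Write $|u|$ for the distance from $u\in U$ to $j(0)$. Choose positive radii $R_i$, with $R_{i+1}\ge R_i+1$, such that:

- $|k(u)-k(u')|\le1/i$ whenever $|u|\ge R_i$ and $\operatorname{dist}(u,u')\le1$;
- every set $\varphi(B_a)$ that meets the ball of radius $R_i$ lies in the ball of radius $R_{i+1}$.

The first condition can be met by Lemma 7(a). The second can be met because these sets are finite and only finitely many of them meet any ball.

Let $r(u)$ be the piecewise linear function of $|u|$ that equals $1$ on $[0,R_1]$ and equals $i$ at $R_i$. It is proper and 1-Lipschitz, and it varies by at most 2 on each $\varphi(B_a)$. The map $rk\colon U\to\mathbb R^3$ changes by at most 3 between points at distance at most 1.

Thus $r\varphi$ descends, up to bounded error, to a proper Lipschitz function on $A$. A partition of unity gives a continuous coarse function $\hat r\colon E\to\mathbb R$ such that $\hat rc-r\varphi$ is bounded. By Tietze's theorem we may add a bounded continuous function so that $\hat r=r$ on $U$. Define
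$$\theta\colon E\to\mathbb R^3,\qquad\theta(u,t)=r(u)\bigl(k(u)-p\bigr)+\hat r(u,t)\,p.$$
By Lemma 7(b), the first term is bounded for $u\in G\cup j(\mathbb R^2)$. Hence $\theta$ is a continuous coarse map with two properties.

1. On $U$ it equals $rk$. In particular $\theta(U)$ misses the open unit ball.
2. The maps $\theta c$ and $\theta\varphi$ are close. They agree on $\pi$, and on $\Omega$ both are close to $(r\varphi)\,p$.

### The class outside the image

The map $j\times\mathrm{id}$ from the half-space $\mathbb R^2\times[0,\infty)$ defines a class in $K_1^{lf}(E,U)$. Its boundary vanishes by (2), so it lifts to a class $y\in K_1^{lf}(E)$.

We compute $\theta_*y\in K_1^{lf}(\mathbb R^3)=\mathbb Z$ by restricting to the open unit ball. By property 1, the result is the degree over the origin of $\psi=\theta\circ(j\times\mathrm{id})$. This is the degree of $\psi/|\psi|$ on the boundary of a large half-ball. On the flat face that map is $kj$, and on the hemisphere it is uniformly near $p$. By Lemma 7(c),
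$$\theta_*y=\pm d.$$

Using $K_1(C^*E)=K_1(C^*A)$, define
$$z=\varphi_*(\operatorname{Ad}J)_*\operatorname{ind}(y)\in K_1(C^*U).$$
Property 2, Lemma 5 and (F1)–(F3) give
$$(\theta|_U)_*z=\theta_*c_*(\operatorname{Ad}J)_*\operatorname{ind}(y)=\operatorname{ind}(\theta_*y)=\pm d\in K_1(C^*\mathbb R^3)=\mathbb Z.$$

On the other hand, $\theta|_U$ misses a ball, so it induces the zero map $K_1^{lf}(U)\to K_1^{lf}(\mathbb R^3)$. By (F2), the homomorphism $(\theta|_U)_*$ therefore vanishes on the image of $\mu_U$. Since $d\ne0$, no nonzero multiple of $z$ lies in that image. This proves Theorem C. ∎

## 8. The boundary conjecture and expanders

**Corollary 8.** The boundary assembly map of Finn-Sell and Wright is not rationally injective for the metric space $G$.

*Proof.* In the commutative ladder of [FW14, §2], the kernel of the map from $KX_0(G)$ to the topological K-theory of the boundary groupoid is generated by the class of a point. That class is zero, because $G$ contains a ray. So the class $\xi$ of §5 has an image of infinite order. By commutativity, the boundary assembly map kills this image. ∎

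Finn-Sell and Wright prove that an expander violates the coarse Baum–Connes conjecture whenever its boundary assembly map is injective [FW14, §4]; compare [HLS02]. That hypothesis cannot be removed.

**Proposition 9.** There is an expander whose coarse assembly map is an isomorphism.

*Proof.* Let $X_0$ be a point. Form $T_N$ from $X_0\sqcup\dots\sqcup X_N$ by joining each vertex of $X_{n+1}$ to its reduction in $X_n$. Degrees are at most 32.

Let $f$ be a function on $T_N$. Write $f_n$ for its mean on $X_n$, and $\mathcal E=\sum_{\text{edges }xy}|f(x)-f(y)|^2$. By Jensen's inequality, the numbers $b_n=|X_{n+1}|^{1/2}|f_{n+1}-f_n|$ satisfy $\sum b_n^2\le\mathcal E$. Since $|X_{n+1}|\ge4|X_n|$,
$$|X_n|^{1/2}|f_n-f_N|\le\sum_{n\le i<N}2^{-(i+1-n)}b_i.$$
Young's inequality gives $\sum_n|X_n||f_n-f_N|^2\le\mathcal E$. Together with (1), this yields $\|f-f_N\|^2\le(1+1/\varepsilon)\mathcal E$. So the coarse disjoint union $T$ of the $T_N$ is an expander.

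Let $p_t$ reduce each vertex of level greater than $t$ to level $t$, and fix the other vertices. Each $p_t$ is 1-Lipschitz on $T_N$, and $p_t$ and $p_{t+1}$ differ by at most one. So $(x,t)\mapsto p_t(x)$, for $x\in T_N$ and $0\le t\le N$, is a coarse homotopy from the retraction onto the level-zero vertices to the identity.

Both sides of the assembly map are invariant under such homotopies [HPR97, BE20]. The level-zero vertices form a space of asymptotic dimension zero, for which the conjecture holds [Yu98]. ∎
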